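\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\spd}{spd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\hreg}{hreg}
\DeclareMathOperator{\st}{st}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Cohen--Macaulay monomial algebras of Stanley depth one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Herzog, Soleyman Jahan and Zheng reduced Stanley's conjecture for monomial factor algebras $S/I$ of depth $t$ to the Cohen--Macaulay case, and deduced it for $t\leq 1$. We determine what happens for every $t$: for all $1\leq s\leq t$ there is a Cohen--Macaulay monomial factor algebra of dimension $t$ and Stanley depth $s$. We also disprove Stanley's conjecture $\sdepth I\geq\depth I$ for monomial ideals and Herzog's conjecture $\sdepth I\geq \sdepth S/I$. Both fail by arbitrarily large amounts.
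\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be any field, $S=K[x_1,\ldots,x_n]$, and let $I\subsetneq J$ be monomial ideals of $S$. A \emph{Stanley decomposition} writes the vector space $J/I$ as a finite direct sum of \emph{Stanley spaces} $x^aK[Z]$, where $Z$ is a set of variables and all monomials of $x^aK[Z]$ lie in $J\setminus I$. The \emph{Stanley depth} $\sdepth J/I$ is the largest $s$ for which there is such a decomposition with $|Z|\geq s$ throughout. Stanley \cite{St} conjectured that the Stanley depth is never smaller than the depth.

By means of their skeleton ideals, Herzog, Soleyman Jahan and Zheng \cite{HSZ} showed that the conjecture holds for all monomial factor algebras $S/I$ of depth $t$ if it holds for the Cohen--Macaulay ones of dimension $t$. This settled the case $t\leq 1$. Later Duval, Goeckner, Klivans and Martin \cite{DGKM} found a Cohen--Macaulay Stanley--Reisner ring of depth $4$ and Stanley depth $3$. To our knowledge no larger gap has been recorded. Katth\"an \cite{K2} proposed a conjecture on Betti posets which implies
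\[
\sdepth S/I\geq \depth S/I-1\qquad\text{and}\qquad \sdepth I\geq \depth I
\]
for all monomial ideals $I$. The second inequality is Stanley's conjecture for ideals, which is not affected by the example in \cite{DGKM}.

The aim of this paper is to find the best lower bound for $\sdepth S/I$ in terms of $\depth S/I$. By \cite{HSZ}, positive depth forces positive Stanley depth. Our main result, Theorem~\ref{main}, says that nothing more is true: \emph{for all $1\leq s\leq t$ there is a Cohen--Macaulay monomial factor algebra of dimension $t$ and Stanley depth $s$.} In particular, Stanley's conjecture holds for all monomial factor algebras of depth $t$ if and only if $t\leq 1$.

In Section~1 we construct, in each dimension $d\geq 2$, a Cohen--Macaulay module $J/I$ of Stanley depth at most one. It has a set of minimal generators which outnumber the translated coordinate planes available to them. In Section~2 we pass from $J/I$ to a factor algebra and then take a skeleton. We also deduce that the conjecture $\hreg(I)\leq\reg(I)$ of Soleyman Jahan, discussed in \cite{HSZ}, fails by any prescribed amount for ideals with linear resolution.

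In Section~3 we pass from $J/I$ to an ideal. We show that Stanley's conjecture fails for ideals of projective dimension two, which is the least possible. We also show that $\depth I-\sdepth I$ and $\sdepth S/I-\sdepth I$ are not bounded above. The last statement disproves a conjecture of Herzog \cite[Conjecture 64]{He}.

The idea of joining many copies of a module, so that by the pigeonhole principle one copy must be decomposed on its own, is due to \cite[Theorem 3.1]{DGKM}. There the copies are glued along an induced subcomplex. Propositions~\ref{cyclic} and~\ref{ideal} join them in other ways, which need no such hypothesis.

\section{Cohen--Macaulay modules of small Stanley depth}

Fix $d\geq 2$ and put $c=2\cdot 3^{d-1}$. Divide the cube $Q=[0,2c]^{d-1}$ into unit cubes, and let $\Delta$ be the barycentric subdivision of this cubical complex. Its vertices are the points of $Q$ with coordinates in $\frac12\ZZ$, and we number them $1,\ldots,n$. For a non-empty face $F$ we denote by $F^\circ\subset Q$ the corresponding relatively open simplex.

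A \emph{box} is a set, possibly empty, of the form
\[
B=Q\cap\prod_{k=1}^{d-1}(\alpha_k,\beta_k)\quad\text{with $\alpha_k,\beta_k\in\ZZ$ and $\beta_k-\alpha_k\leq 2c$.}
\]
The intersection of two boxes is a box. A box is open in $Q$ and is a union of relatively open cubical cells. Now $F^\circ$ lies in a relatively open cell whose barycenter is a vertex of $F$. Therefore
\begin{equation}\label{box}
F^\circ\subset B\iff \text{some vertex of $F$ lies in $B$}.
\end{equation}

Consider the augmented cochain complex of $\Delta$ over $K$, with the face $F$ placed in degree $|F|$. For $G\in\Delta$ let $C^\bullet(G,Q)$ be the subcomplex spanned by all faces $F\supset G$. For a box $B$ let $C^\bullet(G,B)$ be the subcomplex spanned by the non-empty faces $F\supset G$ with $F^\circ\subset B$.

\begin{Lemma}\label{top}
Let $B$ be a box or $B=Q$. Then $H^i(C^\bullet(G,B))=0$ for $i\neq d$.
\end{Lemma}

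\begin{proof}
If $G=\emptyset$ and $B=Q$, the complex computes the reduced cohomology of $Q$, which is zero. In all other cases the simplices $F^\circ$ which occur form an open subset $O$ of $Q$, and
\[
H^i(C^\bullet(G,B))=H^{i-1}(Q,Q\setminus O;K)=H^{i-1}_c(O;K).
\]
We claim that $O$ is empty or homeomorphic to a product of $d-1$ open or half-open intervals. The compactly supported cohomology of a half-open interval vanishes, and that of an open interval is concentrated in degree $1$. So the lemma follows from the claim by the K\"unneth formula.

If $G=\emptyset$, then $O=B$ is a box. The claim holds since no $(\alpha_k,\beta_k)$ contains $[0,2c]$.

If $G\neq\emptyset$, then $O=B\cap\st G$, where $\st G$ is the open star of $G$. Choose $p\in G^\circ$, and let $D\subset \st G$ be the intersection of $Q$ with a small open cube centered at $p$. Both $\st G$ and $D$ are open cones with apex $p$, so rescaling along the rays from $p$ gives a homeomorphism $\st G\to D$. The points other than $p$ in which such a ray meets $\st G$ all lie in one open simplex. Since $B$ is a union of open simplices, the homeomorphism maps $O$ onto $B\cap D$, and this set has the required form.
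\end{proof}

Let $E$ be the set of edges of $\Delta$. Adjacent vertices differ by at most $\frac12$ in each coordinate. This has two consequences. First, each vertex has fewer than $3^{d-1}$ neighbors, so there is a coloring $\chi\colon E\to\{0,\ldots,c-1\}$ in which edges with a common vertex get different colors. Second, for each vertex $j$ we can choose a box $B_j$ containing all vertices which can be reached from $j$ along at most $c$ edges.

Put $m=|E|+1$ and $N=m^c$. A \emph{weighting} $\tau$ assigns to each edge $e=\{i,j\}$ two non-negative integers $\tau(e,i)$ and $\tau(e,j)$ with sum $m-1$. We define $u_\tau\in\NN^n$ by
\[
u_\tau(i)=\sum_{e\ni i}\tau(e,i)\,m^{\chi(e)}.
\]
This is the expansion of $u_\tau(i)$ in base $m$. Hence $u_\tau(i)<N$, and $u_\tau$ determines $\tau$. So the set $U$ of all vectors $u_\tau$ has $m^{|E|}$ elements.

\begin{Lemma}\label{digits}
Let $u,v\in U$, and suppose that $v(i)\leq u(i)$ for all vertices $i\in B_j$. Then $v(j)=u(j)$.
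\end{Lemma}

\begin{proof}
Write $u=u_\tau$ and $v=u_\sigma$. Assume that $v(j)<u(j)$, and set $j_0=j$. Given a vertex $j_k$ with $v(j_k)<u(j_k)$, let $e_k=\{j_k,j_{k+1}\}$ be the edge of highest color at $j_k$ on which $\sigma$ and $\tau$ differ. Then $\sigma(e_k,j_k)<\tau(e_k,j_k)$, and therefore
\begin{equation}\label{reverse}
\sigma(e_k,j_{k+1})>\tau(e_k,j_{k+1}).
\end{equation}
If $k<c$, then $j_{k+1}\in B_j$, so $v(j_{k+1})\leq u(j_{k+1})$. By (\ref{reverse}) this inequality is strict, and so $e_{k+1}$ is defined. Again by (\ref{reverse}) we have $e_{k+1}\neq e_k$, whence $\chi(e_{k+1})>\chi(e_k)$. Thus $e_0,\ldots,e_c$ have $c+1$ different colors, a contradiction.
\end{proof}

For $F\subset\{1,\ldots,n\}$ we write $x_F=\prod_{i\in F}x_i$. We define
\begin{align*}
I&=(x_F^N\colon F\notin\Delta),\\
J_j&=(x_i^N\colon i\in B_j)+\Big(\prod_{i\in B_j}x_i^{u(i)}\colon u\in U\Big),\\
J&=I+(J_1\cap\cdots\cap J_n).
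\end{align*}
For $u\in U$ we have $x^u\in J\setminus I$. If $x_j$ divides $x^u$, then $x^u/x_j\notin J_j$ by Lemma~\ref{digits}, and so $x^u/x_j\notin J$. Hence each $x^u$ is a minimal generator of $J$. In particular $I\subsetneq J\subsetneq S$.

\begin{Theorem}\label{module}
The module $M=J/I$ is Cohen--Macaulay of dimension $d$, and $\sdepth M\leq 1$.
\end{Theorem}

\begin{proof}
We compute $H^i_\mm(M)$ degree by degree from the \v{C}ech complex $\bigoplus_F M_{x_F}$, as in the formulas of Hochster and Takayama \cite{Ta}; see \cite{HM} for quotients of monomial ideals. Let $a\in\ZZ^n$, let $a^+$ be its positive part, and put
\[
G=\{i\colon a(i)<0\},\qquad H=\{i\colon a(i)\geq N\},\qquad A=\{j\colon x^{a^+}\notin J_j\}.
\]
The space $(M_{x_F})_a$ equals $K$ if $x^ax_F^k$ is a monomial of $J\setminus I$ for $k\gg0$, and it is zero otherwise. The ideal $J_j$ involves only the variables $x_i$ with $i\in B_j$, and it contains a power of each of them. So $(M_{x_F})_a\neq0$ if and only if
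\begin{equation}\label{cech}
G\subset F,\qquad F\cup H\in\Delta,\qquad F\cap B_j\neq\emptyset\ \text{ for all $j\in A$}.
\end{equation}
The localization maps between non-zero components are isomorphisms.

Suppose there is some $i\in H$. Then $i\notin G$, and $i\notin B_j$ for all $j\in A$. Thus (\ref{cech}) holds for $F\setminus\{i\}$ if and only if it holds for $F\cup\{i\}$. So in degree $a$ the \v{C}ech complex is the mapping cone of an isomorphism, and it is exact.

Now let $H=\emptyset$. If $G\notin\Delta$, the complex is zero in degree $a$. Otherwise (\ref{box}) shows that it is $C^\bullet(G,B)$, where $B=\bigcap_{j\in A}B_j$, and $B=Q$ if $A=\emptyset$. By Lemma~\ref{top} we conclude that $H^i_\mm(M)=0$ for $i\neq d$. Since $M\neq0$, it is Cohen--Macaulay of dimension $d$.

Assume that $M$ has a Stanley decomposition with $|Z|\geq2$ for all summands. Let $u=u_\tau\in U$. As $x^u$ is a minimal generator of $J$, the summand containing it has the form $x^uK[Z_u]$. Choose two different variables $x_i,x_j\in Z_u$. Then $x^ux_i^Nx_j^N\notin I$, so $e=\{i,j\}$ is an edge of $\Delta$. We assign to $u$ the pair consisting of $e$ and the restriction of $\tau$ to $E\setminus\{e\}$. There are only $|E|\,m^{|E|-1}<|U|$ such pairs, so two vectors $u\neq v$ in $U$ receive the same pair. They agree outside the two coordinates in $e$. Hence the least common multiple of $x^u$ and $x^v$ lies in both $x^uK[Z_u]$ and $x^vK[Z_v]$, a contradiction.
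\end{proof}

\begin{Remark}\label{small}
For $d=2$ there is a much smaller example, obtained by depolarizing the relative complex in \cite[Remark 3.6]{DGKM}. In four variables let
\[
I=(x_1x_4,\ x_1x_3^2,\ x_2^2x_4),\qquad J=I+(x_1x_2,\ x_2^2,\ x_2x_3,\ x_3^2,\ x_3x_4).
\]
Then $S/I$ and $S/J$ are Cohen--Macaulay of dimension $2$ and $1$, so $J/I$ is Cohen--Macaulay of dimension $2$. A two-dimensional Stanley space starting at one of the five generators of $J/I$ must contain one of the four monomials $x_1x_2^2$, $x_2^2x_3$, $x_2x_3^2$, $x_3^2x_4$. Hence $\sdepth J/I\leq1$. In particular, the positive result for quotients of dimension at most two stated in \cite{Po} cannot be applied to arbitrary monomial ideals.
\end{Remark}

\section{Factor algebras and their skeletons}

Let $I\subsetneq J$ be monomial ideals, and choose $g\in\NN^n$ with positive entries such that all minimal generators of $I$ and $J$ divide $x^g$. The \emph{characteristic poset} of $J/I$ is
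\[
P^g_{J/I}=\{a\in\NN^n\colon a\leq g,\ x^a\in J\setminus I\}.
\]
Put $\rho(a)=|\{i\colon a(i)=g(i)\}|$. By \cite[Theorem 2.1]{HVZ}, we have $\sdepth J/I\geq s$ if and only if $P^g_{J/I}$ is a disjoint union of intervals $[a,b]$ with $\rho(b)\geq s$.

For $0\leq j\leq\dim S/I$, the $j$th \emph{skeleton ideal} $I_j$ is generated by $I$ and the monomials $x^a$ with $a\leq g$ and $\rho(a)>j$. We use the following results of \cite[Corollary 1.5, Proposition 2.1 and Corollary 2.3]{HSZ}.
\begin{enumerate}
\item[(S1)] If $j\leq\depth S/I$, then $S/I_j$ is Cohen--Macaulay of dimension $j$.
\item[(S2)] $\sdepth S/I_j\leq\sdepth S/I$ for all $j$.
\item[(S3)] If $\depth S/I\leq1$, then $\sdepth S/I\geq\depth S/I$.
\end{enumerate}
Taking $j=1$, one sees that $\depth S/I\geq1$ implies $\sdepth S/I\geq1$.

\begin{Proposition}\label{cyclic}
Let $I\subsetneq J\subsetneq S$ be monomial ideals. Then there is a monomial factor algebra $R$ with
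\[
\depth R\geq\depth J/I\qquad\text{and}\qquad\sdepth R\leq\sdepth J/I.
\]
\end{Proposition}

\begin{proof}
Let $t=\depth J/I$, $C=P^g_{S/J}$ and $r=|C|+1$. Take $r$ groups of variables, each a copy of $x_1,\ldots,x_n$, and further variables $y_1,\ldots,y_t$. We write the monomials in these variables as $(a_1,\ldots,a_r;b)$ with $a_l\in\NN^n$ and $b\in\NN^t$. Consider those which satisfy:
\begin{enumerate}
\item[(i)] $a_l\notin C$ for at most one $l$;
\item[(ii)] $x^{a_l}\notin I$ for all $l$;
\item[(iii)] $b=0$ if $x^{a_l}\in J$ for some $l$.
\end{enumerate}
This set is closed under taking divisors, so it is the monomial basis of a factor algebra $R$.

The basis elements with $x^{a_l}\in J$ span an ideal $M_l$ of $R$, and by (i) the sum of the $M_l$ is direct. Over the polynomial ring in the $l$th group of variables, $M_l$ is a finite direct sum of copies of $J/I$. Hence $\depth M_l=t$. On $R/\bigoplus_lM_l$ the variables $y_1,\ldots,y_t$ form a regular sequence. The depth lemma now gives $\depth R\geq t$.

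Fix a Stanley decomposition of $R$ with $|Z|\geq s=\sdepth R$ for all summands. By (i), each of the sets $Z$ meets at most one of the $r$ groups. Identify $C^r$ with a set of basis elements by putting $b=0$. Let $C_l\subset C^r$ consist of the elements lying in a summand whose set $Z$ meets the $l$th group. The sets $C_l$ are disjoint, so for some $l$ we have $|C_l|\leq|C|^r/r<|C|^{r-1}$. We can therefore choose $a_k\in C$ for $k\neq l$ such that the monomials
\[
w(a)=(a_1,\ldots,a_{l-1},a,a_{l+1},\ldots,a_r;0)
\]
satisfy $w(a)\notin C_l$ for all $a\in C$.

Let $a\in P^g_{J/I}$, and let $w'K[Z]$ be the summand containing $w(a)$. By (i) and (iii), $Z$ is contained in the $l$th group. Hence $w'=w(a')$ for some $a'\leq a$. If $a'\in C$, then $a'\neq a$, so $Z\neq\emptyset$ and $w(a')\in C_l$, which is impossible. Thus $a'\in P^g_{J/I}$. The vectors $a''\leq g$ with $w(a'')\in w'K[Z]$ then form an interval $[a',a^*]\subset P^g_{J/I}$ with $\rho(a^*)\geq|Z|\geq s$. These intervals partition $P^g_{J/I}$, and so $\sdepth J/I\geq s$.
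\end{proof}

We can now prove the main result.

\begin{Theorem}\label{main}
For all integers $1\leq s\leq t$ there are a polynomial ring $S$ over $K$ and a monomial ideal $I\subset S$ such that $S/I$ is Cohen--Macaulay of dimension $t$ and $\sdepth S/I=s$.
\end{Theorem}

\begin{proof}
Put $d=t-s+1$. Adjoining a variable raises dimension, depth and Stanley depth by exactly one; for the Stanley depth see \cite[Lemma 3.6]{HVZ}. So it suffices to find a Cohen--Macaulay monomial factor algebra of dimension $d$ and Stanley depth $1$.

For $d=1$ take $K[x]$. For $d\geq2$, Theorem~\ref{module} and Proposition~\ref{cyclic} yield a monomial factor algebra $R$ with $\depth R\geq d$ and $\sdepth R\leq1$. By (S1) and (S2), its $d$th skeleton is Cohen--Macaulay of dimension $d$ and has Stanley depth at most $1$. Since its depth is positive, its Stanley depth equals $1$.
\end{proof}

The Stanley depth never exceeds the dimension. So the theorem lists all values which it can take on Cohen--Macaulay monomial factor algebras of positive dimension.

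For a monomial ideal $I$, the number $\hreg(I)$ is the least $h$ such that $I$ has a Stanley decomposition $\bigoplus x^aK[Z]$ with $\deg x^a\leq h$ for all summands.

\begin{Corollary}\label{squarefree}
Let $k\geq1$.
\begin{enumerate}
\item[(a)] There is a squarefree monomial ideal $I$ such that $S/I$ is Cohen--Macaulay and $\sdepth S/I=\depth S/I-k$.
\item[(b)] There is a squarefree monomial ideal with linear resolution for which $\hreg$ exceeds $\reg$ by exactly $k$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Polarization preserves the Cohen--Macaulay property. By \cite[Corollary 4.4]{IKM} it also preserves the difference between depth and Stanley depth. So (a) follows from Theorem~\ref{main}.

For (b) we use Alexander duality, as in \cite{So}. Let $I$ be as in (a). Its dual $I^\vee$ has a linear resolution, and $\reg(I^\vee)=n-\depth S/I$, see \cite{ER}. Take $g=(1,\ldots,1)$. By \cite[Proposition 2.4]{HSZ}, $\hreg(I^\vee)$ is the least $h$ such that $P^g_{I^\vee}$ has a partition into intervals whose lower ends have degree at most $h$. The map $a\mapsto g-a$ is an order reversing bijection from $P^g_{S/I}$ to $P^g_{I^\vee}$. Hence $\hreg(I^\vee)=n-\sdepth S/I$.
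\end{proof}

\section{Applications to the Stanley depth of ideals}

For a module $M$ over a polynomial ring in $n$ variables put $\spd M=n-\sdepth M$. By the Auslander--Buchsbaum formula, Stanley's inequality reads $\spd M\leq\pd M$.

In this section all ideals are squarefree and $g=(1,\ldots,1)$. We identify squarefree monomials with subsets of the set $V$ of variables, and we drop $g$ from the notation. We call $|V\setminus D|$ the \emph{codimension} of an interval $[A,D]$. Then $\spd J/I$ is the least $h$ such that $P_{J/I}$ has a partition into intervals of codimension at most $h$.

\begin{Proposition}\label{ideal}
Let $I\subsetneq J\subset S$ be squarefree monomial ideals, where $J=S$ is allowed. Let $f_1,\ldots,f_p$ be the minimal generators of $I$ in any order, and put $L_k=(f_1,\ldots,f_k)$ and $L_0=0$. Then there is a squarefree monomial ideal $T$ in a polynomial ring $\widetilde S$ such that
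\begin{enumerate}
\item[(a)] $\spd T\geq\spd J/I$;
\item[(b)] $\pd T\leq\max\{\pd J/I,\ \pd L_k/L_{k-1}\ (1\leq k\leq p)\}$;
\item[(c)] $\spd\widetilde S/T\leq\max\{\spd S/J,\ 2+\spd S/L_k\ (0\leq k<p)\}$.
\end{enumerate}
In {\rm(c)} the term $\spd S/J$ is omitted if $J=S$.
\end{Proposition}

\begin{proof}
We use induction on $p$. For $p=0$ take $T=J$. Let $p>0$, let $L=L_{p-1}$, let $W\subset V$ be the support of $f_p$, and put $r=2^n+1$. Replace $W$ by $r$ disjoint copies $W_1,\ldots,W_r$. This gives a set of variables $V'$ and a polynomial ring $S'$. Each variable outside $W$ is regarded as its own single copy.

Let $\varphi\colon S\to S'$ send each variable to the product of its copies. Then $S'$ is free over $S$. We write $I'$, $L'$ and $L_k'$ for the extensions of $I$, $L$ and $L_k$. For $F\subset V'$ let $\pi(F)\subset V$ be the set of variables all of whose copies lie in $F$. Thus $F\in L_k'$ if and only if $\pi(F)\in L_k$.

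The preimage under $\pi$ of an interval $[A,D]$ is a disjoint union of intervals of the same codimension. To see this, sort its elements by the first missing copy of each variable outside $D$ (compare \cite[Proposition 5.2]{IKM}). Together with flatness, this gives
\begin{equation}\label{change}
\spd S'/L_k'\leq\spd S/L_k\qquad\text{and}\qquad\pd L_k'/L_{k-1}'=\pd L_k/L_{k-1}.
\end{equation}

Call $l$ a \emph{gap} of $F$ if $W_l\not\subset F$. Define the squarefree ideal $J'\supset I'$ by
\[
F\in J'\iff\pi(F)\in L,\ \text{ or }\ \pi(F)\in J\text{ and $F$ has at most one gap}.
\]
The ideal $L'$ has $p-1$ generators. By (\ref{change}) and the induction hypothesis for $L'\subsetneq J'$, it is enough to prove
\begin{align}
\spd J'/L'&\geq\spd J/I,\label{one}\\
\pd J'/L'&\leq\max\{\pd J/I,\ \pd I/L\},\label{two}\\
\spd S'/J'&\leq\max\{\spd S/J,\ 2+\spd S/L\}.\label{three}
\end{align}

Write $P_{J'/L'}=P_0\cup P_1\cup\cdots\cup P_r$, where the sets in $P_0$ have no gap and, for $l\geq 1$, those in $P_l$ have the single gap $l$. Then $P_0=P_{I'/L'}$ and $|P_0|\leq2^n$. For $l\geq1$, the map $\pi$ is an isomorphism $P_l\to P_{J/I}$ which preserves codimensions.

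Proof of (\ref{one}): Take an optimal partition of $P_{J'/L'}$. An interval meeting $P_l$, where $l\geq1$, has its lower end in $P_l$ and its upper end in $P_l\cup P_0$. Fewer than $r$ intervals have their upper end in $P_0$. So for some $l$ every interval meeting $P_l$ is contained in $P_l$. These intervals give a partition of $P_{J/I}$ with the same codimensions.

Proof of (\ref{two}): We have $J'/I'\cong\bigoplus_{l=1}^r(J/I)\otimes_SS'$. In the $l$th summand the map $S\to S'$ identifies $W$ with $W_l$, and the summand is embedded by multiplying with all variables of the $W_k$, $k\neq l$. Hence $\pd J'/I'=\pd J/I$. Also $\pd I'/L'=\pd I/L$. Now use the exact sequence
\[
0\longrightarrow I'/L'\longrightarrow J'/L'\longrightarrow J'/I'\longrightarrow0.
\]

Proof of (\ref{three}): Every set without gaps lies in $J'$. For each $l$, the sets outside $J'$ with the single gap $l$ form a copy of $P_{S/J}$, with the same codimensions. The remaining elements of $P_{S'/J'}$ are the sets in $P_{S'/L'}$ with at least two gaps.

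Order each $W_l$. Sort all subsets of $V'$ with at least two gaps by their first two gaps, and by the first missing variable in each of these two. This partitions them into intervals of codimension $2$. Intersect these intervals with those of an optimal partition of $P_{S'/L'}$. By (\ref{change}), each non-empty intersection is an interval of codimension at most $2+\spd S/L$.
\end{proof}

Stanley's inequality holds for monomial ideals of projective dimension at most one \cite[Corollary 7.2]{K1}. This bound is sharp.

\begin{Corollary}\label{pdtwo}
There is a squarefree monomial ideal $T$ with $\pd T=2$ and $\sdepth T<\depth T$.
\end{Corollary}

\begin{proof}
The polarization of the example in Remark~\ref{small} is the module $J/I$ in six variables given by
\[
I=(x_1x_6,\ x_1x_4x_5,\ x_2x_3x_6),\qquad J=I+(x_1x_2,\ x_2x_3,\ x_2x_4,\ x_4x_5,\ x_4x_6).
\]
It has depth $4$ and Stanley depth $3$, see \cite[Remark 3.6 and Section 3.2]{DGKM}. Thus $\pd J/I=2$ and $\spd J/I=3$. With the generators of $I$ in the given order, the modules $L_k/L_{k-1}$ are isomorphic to $S$, $S/(x_6)$ and $S/(x_1)$. Proposition~\ref{ideal} gives an ideal $T$ with $\pd T\leq2$ and $\spd T\geq3$. By the result just quoted, $\pd T=2$.
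\end{proof}

\begin{Corollary}\label{gaps}
Let $k\geq1$.
\begin{enumerate}
\item[(a)] There is a squarefree monomial ideal $T$ with $\sdepth T\leq\depth T-k$.
\item[(b)] There is a squarefree monomial ideal $T\subset\widetilde S$ with $\sdepth T\leq\sdepth\widetilde S/T-k$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) By Corollary~\ref{squarefree} there is a squarefree ideal $\mathfrak a\subset A=K[x_1,\ldots,x_n]$ with $\pd A/\mathfrak a=q$ and $\spd A/\mathfrak a=q+k$ for some $q$. Put $S=A[z_1,\ldots,z_n]$, $I=(\mathfrak a,z_1,\ldots,z_n)$ and $J=S$. Then $\pd J/I=q+n$ and $\spd J/I=q+n+k$.

List the generators of $\mathfrak a$ first. The quotients $L_j/L_{j-1}$ belonging to them are extended from $A$, so they have projective dimension at most $n$. The quotient belonging to $z_i$ is $S/(\mathfrak a,z_1,\ldots,z_{i-1})$, of projective dimension $q+i-1$. So Proposition~\ref{ideal} gives an ideal $T$ with $\pd T\leq q+n$ and $\spd T\geq q+n+k$.

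(b) We use that the maximal ideal of a polynomial ring in $q$ variables has Stanley depth $\lceil q/2\rceil$, see \cite{BHKTY}. Let $q=2k+4$, and let $V$ be the disjoint union of sets $X$, $Y$, $Z$ with $|X|=|Z|=q$ and $|Y|=2q$. Put
\[
I=(X)(Y)+(Z)\qquad\text{and}\qquad J=(X)+(Z).
\]
The poset $P_{J/I}$ consists of the non-empty subsets of $X$, so $\spd J/I=4q-q/2$. Moreover $S/J=K[Y]$, so $\spd S/J=2q$.

List the generators of $(X)(Y)$ first. We claim that $\sdepth S/L_j\geq q$ for all $j$. This is clear as long as no variable of $Z$ occurs in $L_j$. After that, $S/L_j$ is a polynomial extension of
\[
K[X,Y]/(X)(Y)=K[X]\oplus(Y)K[Y],
\]
and both summands have Stanley depth $q$. This proves the claim, and so $\spd S/L_j\leq3q$ for all $j$. Proposition~\ref{ideal} now gives an ideal $T$ with
\[
\spd T-\spd\widetilde S/T\geq(4q-q/2)-(3q+2)=k.\qedhere
\]
\end{proof}

Two questions remain open. The algebras of Theorem~\ref{main} are in general not squarefree, and polarization raises their dimension. So we do not decide whether every two-dimensional Cohen--Macaulay simplicial complex is partitionable, see \cite{DGKM, Wo}. Also, Proposition~\ref{ideal} adds many variables, and we do not know whether there are monomial ideals of bounded Stanley depth and arbitrarily large depth.

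\end{document}
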